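\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\sZ}{{}^\ast\mathbb{Z}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
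\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Bor}{\operatorname{Bor}}
\newcommand{\poly}{\operatorname{poly}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\t}[1]{\tilde{#1}}
\newcommand{\step}[1]{\vspace{7pt}\emph{Step #1.}\quad}

\begin{document}

\title{\textbf{A Host--Kra theorem for Walsh's averages}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Walsh proved that nonconventional ergodic averages along polynomial sequences in a nilpotent group converge in norm. We find characteristic factors for all of these averages. After an extension of the system, the limit depends on each function only through its conditional expectation onto a finite join of pro-nilfactors of explicit subactions. This answers a question of Austin. It is deduced from a description of the joint distribution of the pro-nilfactors of arbitrary subactions of a nilpotent action.
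\end{abstract}

\section{Introduction}

Let $T$ be a probability-preserving action of a countable nilpotent group $G$ on a standard Borel space $(X,\mu)$. Walsh~\cite{Wal} showed that for polynomial sequences $p_1,\dots,p_k:\bbZ\to G$ and functions $f_1,\dots,f_k\in L^\infty(\mu)$ the limit
\begin{equation}\label{eq:av}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N (f_1\circ T^{p_1(n)})\cdots(f_k\circ T^{p_k(n)})
\end{equation}
exists in $L^2(\mu)$. For $G=\bbZ$ much more is known: by work of Host and Kra~\cite{HK,HKpoly}, Ziegler~\cite{Zie} and Leibman~\cite{Lei05}, the limit is governed by the nilsystem factors of $X$. Walsh's argument gives no information of this kind. Austin~\cite{AusW} recast it in terms of couplings with certain `canonical processes', and closed by asking for the factors responsible for~(\ref{eq:av}) and for the structure of those processes. This paper describes both.

For a finitely generated subgroup $H\le G$, let $\cZ_H$ be the $\sigma$-algebra generated by the functions that are nilsequences along almost every $H$-orbit (Definition~\ref{dfn:nil}). This is the pro-nilfactor of the $H$-subaction, which need not be ergodic; it contains all the $H$-invariant sets. For a polynomial sequence $q$, put
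\[G(q):=\langle q(m)^{-1}q(n):\ m,n\in\bbZ\rangle .\]

\begin{thm}\label{thm:A}
Every probability-preserving action of a countable nilpotent group $G$ has an extension $(X,\mu,T)$ with the following property. Let $p_1,\dots,p_k:\bbZ\to G$ be any polynomial sequences, let $p_0:=e$, and let
\[\Sigma_i:=\bigvee_{0\le j\le k,\ j\ne i}\cZ_{G(p_jp_i^{-1})}\qquad(0\le i\le k).\]
Then for all $f_1,\dots,f_k\in L^\infty(\mu)$ the limit~(\ref{eq:av}) is $\Sigma_0$-measurable, and it is unchanged when each $f_i$ is replaced by $\sfE(f_i\,|\,\Sigma_i)$.
\end{thm}

An extension is needed already for two commuting transformations~\cite{AusP,Hos}. The subgroups cannot be enlarged, except by finite index, since the functions invariant under $G(p_jp_i^{-1})$ affect the limit even when all functions other than the $i$th and $j$th are constant. On the other hand, we obtain no bound on the step of the nilsequences involved.

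Theorem~\ref{thm:A} rests on a statement that does not mention averages.

\begin{thm}\label{thm:B}
In the same extension, for all finitely generated $H_0,\dots,H_k\le G$, the $\sigma$-algebras $\cZ_{H_0}$ and $\bigvee_{j\ge1}\cZ_{H_j}$ are relatively independent over $\bigvee_{j\ge1}\cZ_{\langle H_0,H_j\rangle}$.
\end{thm}

For $G=\bbZ^d$ this is a version, without bounds on the step, of the structural conjecture in Austin's thesis~\cite[Conjecture 6.0.8]{AusT}. Sometimes the extension can be discarded at the end, as in the following case.

\begin{cor}\label{cor}
Let $T_1,\dots,T_k$ be probability-preserving transformations that generate a nilpotent group. Let $r_1,\dots,r_k\in\bbZ[n]$ be nonzero, pairwise linearly independent, and zero at $0$. If, for some $i$, all the Host--Kra seminorms of $f_i$ with respect to $T_i$ vanish, then $\frac1N\sum_{n=1}^N\prod_jf_j\circ T_j^{r_j(n)}\to0$ in $L^2(\mu)$.
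\end{cor}

Most earlier results beyond $G=\bbZ$ concern commuting transformations. Austin~\cite{AusP} found extensions of this kind for linear averages in independent directions (see also Host~\cite{Hos}) and for three directions in $\bbZ^2$. Leng~\cite{Len} described the box factors whose directions are coordinate axes and copies of the whole group. Donoso, Ferr\'e Moragues, Koutsogiannis and Sun~\cite{DFKS} controlled all polynomial averages in $\bbZ^d$ by box seminorms along leading coefficients, without describing the resulting factors. Frantzikinakis and Kuca~\cite{FK} proved the commutative case of Corollary~\ref{cor}, with a seminorm of bounded order. For noncommutative $G$, Bergelson and Leibman~\cite{BL} analysed two linear sequences, and Koutsogiannis, Kuca and Sun~\cite{KKS} treated two-step groups and polynomials of distinct degrees. Andreevski and Hern\'andez~\cite{AH} have shown that the associated scalar correlation sequences are always sums of a nilsequence and a null sequence.

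We prove Theorem~\ref{thm:B} in Section~\ref{sec:ind} by induction on the dimension of $G$. The main observation is that a failure of normality helps. If $H_0$ is not normal, then a version of Bergelson's PET induction~\cite{Ber} moves the whole problem into a smaller group. If all the subgroups are normal, then their cosets are affine subspaces in exponential coordinates, and the problem becomes one about finite abelian groups. Theorem~\ref{thm:A} follows by applying the result repeatedly to Austin's canonical processes. This passes through a noncommutative group even when $G$ is abelian.

The abelian problem is a form of the inverse problem for directional Gowers norms, raised in~\cite{AusD} and solved for particular directions in~\cite{Len,Mil}. We prove what we need in Sections~\ref{sec:ab} and~\ref{sec:coh}, starting from the inverse theorem of Green, Tao and Ziegler~\cite{GTZ}. The idea of deriving ergodic structure from a finitary inverse theorem comes from Tao and Leng (see~\cite{Len}), and that of attacking such equations through group cohomology comes from~\cite{AusD}.

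\section{Background}\label{sec:back}

\subsection{Nilpotent groups and nilsequences}

The following facts are standard~\cite{Rag,Lei98}. A finitely generated nilpotent group has a torsion-free normal subgroup of finite index. If $G$ is finitely generated, nilpotent and torsion-free, then $\log G$ spans a rational Lie algebra $\fg$, and after passing to finite index one may assume that $\log G$ is an additive lattice. Two subgroups of $G$ are commensurable exactly when their logarithms span the same subalgebra. Polynomial sequences in a nilpotent group form a group. Each takes values in a finitely generated subgroup, is periodic in finite quotients, and has polynomial logarithm in torsion-free quotients.

Our nilmanifolds $L/\Gamma$ always have $L$ connected and simply connected. Enumerate them and give each a Riemannian metric. A \textbf{nilsequence of complexity at most $M$} on $\bbZ^r$ is a function $F(g(n)\Gamma)$, where $L/\Gamma$ is one of the first $M$ nilmanifolds, $F$ has supremum and Lipschitz constant at most $M$, and $\log g$ is a polynomial of degree at most $M$. Nilsequences on a finitely generated torsion-free nilpotent group are defined using Mal'cev coordinates.

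Bounded complexity is preserved by sums, products, and polynomial substitutions of bounded degree with arbitrary coefficients. It is also preserved by pointwise limits. Indeed, $g$ belongs to the group $\poly(\bbZ^r,L)$ of polynomial maps adapted to a rational filtration depending only on $L$ and $M$, and $\poly(\bbZ^r,\Gamma)$ is cocompact in that group.

\subsection{Pro-nilfactors and sated extensions}

As in~\cite{AusW}, a \textbf{$G$-space} is a probability-preserving action by homeomorphisms of a compact metric space. Every action under consideration has such a model.

\begin{dfn}\label{dfn:nil}
Let $H\le G$ be finitely generated, and let $H'\le H$ be torsion-free of finite index. A function $f\in L^\infty(\mu)$ is \textbf{$H$-nil} if there is an $M$ such that, for almost every $x$, the function $h\mapsto f(T^hx)$ on $H'$ is a nilsequence of complexity at most $M$. These functions generate the $\sigma$-algebra $\cZ_H$.
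\end{dfn}

The choice of $H'$ is immaterial, since cosets of finite-index subgroups are periodic in Mal'cev coordinates. The $H$-nil functions form a $\ast$-algebra, and so are dense in $L^2(\cZ_H)$. They remain $H$-nil when lifted to an extension. If $H\le K$ then $\cZ_K\subseteq\cZ_H$, with equality when the index is finite. If $f$ is $H$-nil then $f\circ T^g$ is $g^{-1}Hg$-nil. Finally, the converse to the inverse theorem~\cite[Theorem 1.6.12]{Tao}, applied along orbits, gives
\begin{equation}\label{eq:conv}
F\not\perp\cZ_{\langle g\rangle}\ \Longrightarrow\ \text{some Host--Kra seminorm of $F$ for $T^g$ is nonzero}.
\end{equation}
Here and below, $F\perp\cY$ means that $\sfE(F\,|\,\cY)=0$. An empty join is the trivial $\sigma$-algebra.

Following~\cite{AusP}, call a $G$-space $X$ \textbf{sated} if, for every extension $\pi:X'\to X$ and all finitely generated $H_1,\dots,H_k\le G$,
\[f\perp\bigvee_j\cZ_{H_j}(X)\quad\Longrightarrow\quad f\circ\pi\perp\bigvee_j\cZ_{H_j}(X').\]
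The same implication then holds for countable joins.

\begin{lem}\label{lem:sated}
Every $G$-space has a sated extension. A sated $G$-space is sated as a $G'$-space for every $G'\le G$.
\end{lem}

\begin{proof}
The quantity $\|\sfE(f\,|\,\bigvee_j\cZ_{H_j})\|_2$ can only increase under extension. Build a tower $X_0\leftarrow X_1\leftarrow\cdots$ in which $X_{t+1}$ brings one such quantity within $2^{-t}$ of its supremum over all extensions of $X_t$. Arrange that every pair consisting of a list of subgroups and a member of a fixed countable dense subset of some $L^2(X_t)$ is treated infinitely often. No extension of the inverse limit increases any of these quantities, so the inverse limit is sated. The second assertion holds because every extension of the $G'$-subaction is an intermediate $G'$-factor of an extension of the $G$-space~\cite[Theorem 2.1]{AusW}.
\end{proof}

We shall prove Theorems~\ref{thm:A} and~\ref{thm:B} for every sated $G$-space.

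\subsection{Hyperfinite abelian groups}

We work in a countably saturated ultrapower. We use Loeb measure, internal liftings of measurable functions and Keisler's Fubini theorem without comment.

A \textbf{space} is an internal group isomorphic to $\prod_{i=1}^r\sZ/\ell_i$, where $r$ is standard and the $\ell_i$ are infinite primes, not necessarily distinct. Its dimension is $r$, and it carries its uniform Loeb measure. A \textbf{subspace} is an internal subgroup. Subspaces and quotients are again spaces, and every subspace has a complement.

Let $H$ be a subspace of $V$. Coordinates on $H$ and an internal choice of base points identify each coset of $H$ with a box $\prod_i[0,\ell_i)$. Consider the internal functions on $V$ that restrict to an internal nilsequence of complexity at most $M$ on every such box, for some standard $M$. Their standard parts generate a $\sigma$-algebra, again written $\cZ_H$. We shall see in~(\ref{eq:GTZ}) that it does not depend on these choices.

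\begin{thm}\label{thm:C}
Let $K,J_1,\dots,J_k$ be subspaces of a space $V$. If $f\in L^\infty(\cZ_K)$ and $f\perp\bigvee_j\cZ_{K+J_j}$, then $f\perp\bigvee_j\cZ_{J_j}$.
\end{thm}

We assume this in the next section and prove it in Sections~\ref{sec:ab} and~\ref{sec:coh}.

\section{The induction on the acting group}\label{sec:ind}

Until further notice $G$ is finitely generated and torsion-free. We may then index the $\sigma$-algebras $\cZ_H$ by subalgebras of the rational Lie algebra $\fg$. Put
\[\cW_\fh:=\bigvee_{\fk\supsetneq\fh}\cZ_\fk\ \subseteq\ \cZ_\fh,\]
and call $f$ \textbf{$\fh$-pure} if $f\in L^\infty(\cZ_\fh)$ and $f\perp\cW_\fh$.

\begin{prop}\label{prop:pure}
In a sated $G$-space, every $\fh$-pure function is orthogonal to $\bigvee_{\fb\not\subseteq\fh}\cZ_\fb$.
\end{prop}

We prove this by induction on $\dim\fg$, the case $\fg=0$ being trivial. Fix $G$ and a sated $G$-space, and assume the proposition in all smaller dimensions.

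\subsection{Subgroups that are not normal}

\begin{lem}\label{lem:nonnormal}
Proposition~\ref{prop:pure} holds when $\fh$ is not an ideal.
\end{lem}

\begin{proof}
The normalizer of $\fh$ is a proper subalgebra, so it lies in an ideal $\fg'$ of codimension one. Write $\fg'=\ker y$ for a linear functional $y$. Let $f$ be $\fh$-pure. Call a finite set $S\subset\fg\setminus\fh$ \textbf{active} if $y(S)\subseteq\{0,1\}$ and $f\not\perp\bigvee_{v\in S}\cZ_{\bbQ v}$, and put $S_1:=S\setminus\fg'$.

If the conclusion fails for $f$, then there is an active set. By Lemma~\ref{lem:sated} and the inductive hypothesis for $G\cap\exp\fg'$, no active set has $S_1=\emptyset$. We obtain a contradiction by producing one that does.

\step{1} We claim that if $S$ is active and $a\in S_1$, then there is an active set $S'$ with
\begin{equation}\label{eq:move}
S'_1\subseteq\{e^{t\operatorname{ad}a}v:\ t\in\bbQ,\ v\in S_1\setminus\{a\}\}.
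\end{equation}
Choose $f_v\in L^\infty(\cZ_{\bbQ v})$ with $\int f\prod_{v\in S}f_v\,\d\mu\ne0$. Let $F:=f\prod_{v\ne a}f_v$, and let $g\ne e$ lie in $G\cap\exp\bbQ a$. By~(\ref{eq:conv}) there is an $l$ such that
\[\int\prod_{\omega\in\{0,1\}^l}\mathcal C^{|\omega|}F\circ T^{g^{\omega\cdot h}}\,\d\mu\ne0\]
for some $h\in\bbZ^l$ whose entries are all as large as we please. Here $\mathcal C$ is complex conjugation.

The term $\omega=0$ contains $f$. Every other copy of $f$ is measurable for $\cZ_{\fh'}$, where $\fh'=e^{t\operatorname{ad}a}\fh$ with $t\ne0$. Since $a$ does not normalize $\fh$, we have $\fh'\ne\fh$, and so $\fh'$ contains a vector of $\fg'\setminus\fh$. Every copy of $f_v$ is measurable for $\cZ_{\bbQ v'}$, where $v'=e^{t\operatorname{ad}a}v$ and $t$ is zero or large. We have $y(v')=y(v)$. Also $v'\notin\fh$, because $v'$ is a polynomial in $t$ whose value at $0$ is not in $\fh$. These vectors together form the required set $S'$.

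\step{2} Call the passage from $S$ to $S'$ a move at $a$. Let $\fg=\fg^1\supseteq\fg^2\supseteq\cdots$ be the lower central series. We show by descending induction on $i$ that, for any coset $B$ of $\fg^i$, finitely many moves at points of $B$ make $S_1\cap B$ empty.

If $B=\{a\}$, then one move suffices, since $e^{t\operatorname{ad}a}$ is a bijection fixing $a$. In general, if $a,v\in B$ then $[a,v]=[a,v-a]\in\fg^{i+1}$. Thus $e^{t\operatorname{ad}a}$ maps each coset of $\fg^{i+1}$ inside $B$ onto itself. By~(\ref{eq:move}), once such a coset is disjoint from $S_1$ it stays so under moves at points of $B$. Only finitely many of them meet $S_1$, and we empty these one after another. The case $i=1$ gives $S_1=\emptyset$.
\end{proof}

\subsection{Normal subgroups}

\begin{lem}\label{lem:normal}
If $\fh,\fh_1,\dots,\fh_k$ are ideals and no $\fh_j$ lies in $\fh$, then every $\fh$-pure function is orthogonal to $\bigvee_j\cZ_{\fh_j}$.
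\end{lem}

\begin{proof}
Suppose that $f$ is $\fh$-pure, that $f_j$ is $\fh_j$-nil, and that $\int f\prod_jf_j\,\d\mu\ne0$. The image of $\fh_j$ in $\fg/\fh$ is a nonzero ideal, so some $v_j\in\fh_j\setminus\fh$ is central modulo $\fh$. By Lemma~\ref{lem:sated} we may replace $\fg$ by $\fh+\sum_j\bbQ v_j$, intersecting each $\fh_j$ with this algebra, and then pass to finite index. So we may assume that $\fg/\fh$ is abelian, that $\log G$ is a lattice, and that $v_j\in\log G$. Put $\fk_j:=\fh+\bbQ v_j$. We contradict satedness by finding an extension in which $f\not\perp\bigvee_j\cZ_{\fk_j}$.

\step{1} Choose coordinates $(t,u)\in\bbZ^s\times\bbZ^r$ on $\log G$ along a central flag, with $\fh=\{t=0\}$. Left multiplication by a fixed element of $G$ adds a constant to $t$, and adds to $u_i$ a polynomial in $t,u_1,\dots,u_{i-1}$. Take infinite primes $\ell_0<\ell_1<\dots<\ell_r$, each exceeding all standard powers of the one before. Let
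\[V:=(\sZ/\ell_0)^{s}\times(\sZ/\ell_0)^r\times\prod_{i=1}^r\sZ/\ell_i .\]
Identify $V$ with a box of integer points $(t,u',u)$, and define
\[\gamma(t,u',u):=\exp(t,u'+u)\in{}^\ast G.\]
There is an action of $G$ on $V$, defined almost everywhere, that fixes $u'$ and makes $\gamma$ equivariant. Each element moves each coordinate by an infinitesimal fraction of its range, and preserves Loeb measure. Let $G$ act on the Loeb space ${}^\ast X\times V$ through the second coordinate. Then
\[\pi(x,v):=\st(T^{\gamma(v)}x)\]
is a factor map onto $X$. By Lusin's theorem, $\phi\circ\pi=\st\,{}^\ast\phi(T^{\gamma(v)}x)$ almost everywhere for every $\phi\in L^\infty(\mu)$.

\step{2} Let $\mathfrak n$ be an ideal, let $z\in\log G$, and let $w\in\mathfrak n\cap\log G$. The map $w\mapsto\exp(z+w)\exp(-z)$ is a bijection onto $G\cap\exp\mathfrak n$. Both it and its inverse are polynomial, of degree bounded independently of $z$. So nilsequences of bounded complexity on a coset of $G\cap\exp\mathfrak n$ are the same as nilsequences of bounded complexity on the corresponding additive coset.

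Let $K:=\{t=0\}\le V$, and let $J_j$ be the subspace generated by $(v_j,0)$, with $v_j$ placed in the coordinates $(t,u')$. A coset of $J_j$ consists of boundedly many line segments in the box, and the indicator of an interval can be approximated by nilsequences. Hence, for almost every $x$, the function $f_j\circ\pi(x,\cdot)$ is $\cZ_{J_j}$-measurable. Approximating $f$ by $\fh$-nil functions shows in the same way that $f\circ\pi(x,\cdot)$ is $\cZ_K$-measurable.

The product of these functions has nonzero integral over $V$ for a non-null set of $x$. By Theorem~\ref{thm:C}, for each such $x$ there are a standard $M$ and internal functions $F_{j,x}$, which are nilsequences of complexity at most $M$ on the cosets of $K+J_j$, such that
\[\operatorname{Re}\int_Vf\circ\pi(x,v)\prod_j\st F_{j,x}(v)\,\d v>1/M.\]
As coordinates on $K+J_j$ we use $u'$, $u$, and the multiple of a primitive integer vector in the $t$-direction of $v_j$.

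One value of $M$ works on an internal set of $x$ of positive measure. On that set we choose the $F_{j,x}$ internally, constant in $x$ on the cells of a hyperfinite partition on which all the numbers ${}^\ast f(T^{\gamma(v)}x)$ vary infinitesimally. Elsewhere we set them to zero. With $\phi_j(x,v):=\st F_{j,x}(v)$, we have $\int(f\circ\pi)\prod_j\phi_j\ne0$.

\step{3} Almost every orbit of $G\cap\exp\fk_j$ stays in one coset of $K+J_j$ and never crosses the boundary of its box. It is parametrized by a polynomial of bounded degree. Since bounded complexity survives pointwise limits, $\phi_j$ is $\fk_j$-nil. The joint law of $\pi$ and all the $G$-translates of the $\phi_j$ is therefore the required extension of $X$.
\end{proof}

The \textbf{weight} of a finite set of subalgebras is the list of its numbers of members of dimension $0,1,2,\dots$. Weights are well-ordered lexicographically. The weight drops if a member is deleted, or is replaced by finitely many strictly larger subalgebras.

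\begin{proof}[Proof of Proposition~\ref{prop:pure}]
By Lemma~\ref{lem:nonnormal} we may assume that $\fh$ is an ideal. Suppose that $\int f\prod_jf_j\,\d\mu\ne0$, where $f$ is $\fh$-pure, $f_j\in L^\infty(\cZ_{\fh_j})$ and no $\fh_j$ lies in $\fh$. Choose such an example with $\{\fh_j\}$ of least weight.

No $\fh_j$ contains another, since the two functions could be merged. No $\fh_j$ contains $\fh$, since then $ff_j$ would be $\fh$-pure. If some $\fh_j$ were not an ideal, Lemma~\ref{lem:nonnormal} would let us replace $f_j$ by $\sfE(f_j\,|\,\cW_{\fh_j})$. We could then replace it by a finite product of functions attached to strictly larger subalgebras, which lowers the weight. So every $\fh_j$ is an ideal, contrary to Lemma~\ref{lem:normal}.
\end{proof}

\subsection{Canonical processes, and the main theorems}

Let $\cU$ be an upward-closed set of subalgebras. Call $F\in L^\infty(\mu)$ \textbf{$\cU$-adapted} if
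\[Ff\perp\bigvee_{\fb\not\subseteq\fa}\cZ_\fb\qquad\text{whenever $\fa\notin\cU$ and $f$ is $\fa$-pure}.\]
By Proposition~\ref{prop:pure}, every bounded function measurable for $\bigvee_{\fk\in\cU}\cZ_\fk$ is $\cU$-adapted.

\begin{lem}\label{lem:adapted}
If $X$ is sated and $F$ is $\cU$-adapted, then for every $\fh$ the function $\sfE(F\,|\,\cZ_\fh)$ is measurable for $\cY:=\bigvee_{\fk\in\cU,\,\fk\supseteq\fh}\cZ_\fk$.
\end{lem}

\begin{proof}
Subtracting $\sfE(F\,|\,\cY)$, we may assume that $F\perp\cY$. If $F\not\perp\cZ_\fh$, choose a set $\{\fa_j\}$ of subalgebras containing $\fh$, of least weight, such that $\int F\prod_jf_j\,\d\mu\ne0$ for some $f_j\in L^\infty(\cZ_{\fa_j})$. There are no inclusions among the $\fa_j$, and some $\fa_j$ is not in $\cU$. Adaptedness lets us replace that $f_j$ by $\sfE(f_j\,|\,\cW_{\fa_j})$, and this lowers the weight as before.
\end{proof}

Now let $G$ be any countable nilpotent group, and let $X$ be sated.

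\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:sated} we may pass to a torsion-free subgroup of finite index in $\langle H_0,\dots,H_k\rangle$. This changes each group in the statement by finite index only. Apply Lemma~\ref{lem:adapted} with $\fh$ the Lie algebra of $H_0$, with $\cU$ the upward closure of the Lie algebras of $H_1,\dots,H_k$, and with $F$ measurable for $\bigvee_{j\geq1}\cZ_{H_j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
\emph{Step 1.}\quad For $f_0\in L^\infty(\mu)$ we have
\[\int\prod_{j=0}^kf_j\circ T^{p_j(n)}\,\d\mu=\int f_i\prod_{j\ne i}f_j\circ T^{p_j(n)p_i(n)^{-1}}\,\d\mu .\]
So, given Walsh's theorem, the assertion about $f_i$ follows from the assertion about $\Sigma_0$ for the sequences $p_jp_i^{-1}$. It remains to prove that the limit $F$ in~(\ref{eq:av}) is $\Sigma_0$-measurable.

We may assume that $G$ is finitely generated. Take a torsion-free normal subgroup of finite index, and let $Q$ be a common period of the $p_j$ modulo this subgroup. On the residue class of $r$ modulo $Q$, replace $p_j$ by $p_j(r)^{-1}p_j(Qn+r)$ and $f_j$ by $f_j\circ T^{p_j(r)}$. This changes $G(p_j)$ by finite index only, because a polynomial that lies in a subalgebra infinitely often lies in it always. So we may assume that $G$ is torsion-free.

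Let $\cU$ be the upward closure of the Lie algebras of the groups $G(p_j)$. By Lemma~\ref{lem:adapted} with $\fh=0$, it suffices to show that $F$ is $\cU$-adapted.

\step{2} We use the canonical process of~\cite{AusW}, indexed by a slightly larger group. Let $d$ bound the degrees of the $\log p_j$. Let
\[\t\fg:=\sum_{i\geq1}\fg^i\otimes\bbQ[n]_{\le di},\]
and let $\t G$ be the group of $G$-valued sequences with logarithm in $\t\fg$. It contains the $p_j$, and it contains $G$ as the constant sequences. Let $\t H:=\t G\rtimes\langle\alpha\rangle$, where $\alpha q\alpha^{-1}=q(\cdot-1)$. This group is finitely generated, torsion-free and nilpotent. Its Lie algebra is $\t\fg\rtimes\bbQ\partial$, where $\partial$ acts by differentiation.

Let $\t H$ act on $Y:=X^{\t G}$ by
\[(S^ry)_q:=y_{qr},\qquad (S^\alpha y)_q:=y_{q(\cdot+1)}.\]
Let $\nu$ be a limit point of the laws of $(T^{q(n)}x)_{q\in\t G}$, where $x$ has law $\mu$ and $n$ is uniform in $\{1,\dots,N\}$. Then $\nu$ is $\t H$-invariant. Each coordinate always has law $\mu$, so integrals of finite products of bounded measurable functions of single coordinates pass to the limit. The map $\pi(y):=y_e$ is $\alpha$-invariant and is a factor map of $G$-spaces. For $\phi\in L^\infty(\mu)$ we have
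\begin{equation}\label{eq:process}
\int\phi F\,\d\mu=\int(\phi\circ\pi)\prod_jf_j\circ\pi\circ S^{p_j}\,\d\nu .
\end{equation}
Replace $Y$ by a sated extension as an $\t H$-space.

\step{3} Let $\fa\notin\cU$ and let $f$ be $\fa$-pure. Let $\t\fa$ consist of the $\fa$-valued members of $\t\fg$, and put $\fh:=\t\fa\rtimes\bbQ\partial$. We claim that $f\circ\pi$ is $\fh$-pure.

If $\phi$ is $\fa$-nil, then $q\mapsto\phi(T^{q(n)}x)$ is a nilsequence on $\t G\cap\exp\t\fa$ whose complexity is bounded independently of $n$. Passing to the limit, the same holds for $q\mapsto\phi(y_q)=\phi\circ\pi(S^{\alpha^mq}y)$, for almost every $y$. Thus $\phi\circ\pi$ is $\fh$-nil, and so $f\circ\pi$ is $\cZ_\fh$-measurable.

Next let $\fk\supsetneq\fh$. Since $\partial$ acts nilpotently on the nonzero space $(\fk\cap\t\fg)/\t\fa$, there is a $q\in(\fk\cap\t\fg)\setminus\t\fa$ with $q'\in\t\fa$. Then $q-q(0)\in\t\fa$, so the constant $q(0)$ lies in $\fk$ and not in $\fa$. Hence $\fk\cap\fg\supsetneq\fa$. It follows that $\cW_\fh$ is contained in the $\sigma$-algebra $\cW_\fa$ of the $G$-space $Y$. Since $X$ is sated, $f\circ\pi$ is orthogonal to the latter. This proves the claim.

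\step{4} Take $\phi=f\prod_l\phi_l$ in~(\ref{eq:process}), where $\phi_l$ is $\fb_l$-nil and $\fb_l\not\subseteq\fa$. Then $\phi_l\circ\pi$ is $\fb_l$-nil, and $\fb_l\not\subseteq\fh$. The function $f_j\circ\pi\circ S^{p_j}$ is invariant under
\[p_j^{-1}\alpha p_j=p_j^{-1}\,p_j(\cdot-1)\,\alpha.\]
This element is not in $\exp\fh$, since otherwise $G(p_j)\subseteq\exp\fa$ and so $\fa\in\cU$. By Proposition~\ref{prop:pure} for $\t H$, the integral~(\ref{eq:process}) vanishes. So $F$ is $\cU$-adapted.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $p_j:=T_j^{r_j}$. For $j\ne0,i$, the group $G(p_jp_i^{-1})$ has an image of finite index in the abelianization of $\langle T_i,T_j\rangle$, and so it has finite index in that nilpotent group. Also $G(p_i^{-1})$ has finite index in $\langle T_i\rangle$. Thus $\Sigma_i=\cZ_{\langle T_i\rangle}$. The seminorms of $f_i$ do not change under lifting, so the result follows from~(\ref{eq:conv}) and Theorem~\ref{thm:A}.
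\end{proof}

\section{The abelian problem}\label{sec:ab}

In this section a \textbf{factor} is a complete sub-$\sigma$-algebra of the Loeb $\sigma$-algebra of a space. We write $T^hf:=f(\cdot+h)$, and `invariant' refers to all translations. The symbol $L^0$ denotes measurable functions with values in $\bbT=\bbR/\bbZ$, modulo null sets, and $e(t):=e^{2\pi it}$.

\subsection{Box factors}

For a tuple $\bH=(H_1,\dots,H_s)$ of subspaces of $V$, the box seminorm is given by
\[\|f\|_\bH^{2^s}:=\int_V\int_{H_1\times\dots\times H_s}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(x+\omega\cdot h)\,\d h\,\d x.\]
The \textbf{dual functions} $\int\prod_{\omega\ne0}T^{\omega\cdot h}f_\omega\,\d h$, with $f_\omega$ bounded, generate an invariant factor $Z(\bH)$. The empty tuple gives the trivial factor. We write $\bH_{\hat\imath}$ for $\bH$ with its $i$th entry removed.

\begin{thm}\label{thm:D}
For every tuple of subspaces, $Z(H_1,\dots,H_s)\subseteq\bigvee_i\cZ_{H_i}$.
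\end{thm}

We begin with five basic facts.

\vspace{5pt}
(a) An integral $\int F(\cdot,t)\,\d t$ lies in the closed convex hull in $L^2$ of the sections $F(\cdot,t)$, as one sees by random sampling. A product of two dual functions is an integral of dual functions. So the dual functions span $L^2(Z(\bH))$, and the Gowers--Cauchy--Schwarz inequality shows that $\|f\|_\bH=0$ if and only if $f\perp Z(\bH)$. The seminorm, and hence the factor, increases when an entry is added or made smaller.

(b) The operator $\sfE(\,\cdot\,|\,Z(\bH))$ preserves $L^2(\cY)$ for every invariant factor $\cY$. Indeed, the dual functions of $\cY$-measurable functions generate a factor inside $\cY\wedge Z(\bH)$, and a function in $L^\infty(\cY)$ that is orthogonal to this factor has seminorm zero.

(c) Let $\cY$ be a countable join of box factors whose subspaces all lie in $U\le V$. Then $\sfE(\,\cdot\,|\,\cY)$ may be computed separately on almost every coset of $U$. For dual functions restrict to dual functions. Conversely, if $f$ correlates with a product of dual functions on a non-null set of cosets, then it does so uniformly on an internal set of positive measure, where the witnesses can be chosen internally.

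(d) The inverse theorem~\cite{GTZ} says that a bounded function on an interval with large $U^{s}$ norm correlates with a nilsequence of bounded complexity. This and its converse extend to boxes by the usual Freiman embedding. Choosing witnesses internally on each coset gives
\begin{equation}\label{eq:GTZ}
\cZ_H=\bigvee_{s\geq 1}Z(\underbrace{H,\dots,H}_{s}).
\end{equation}
In particular, a $\cZ_H$-measurable function restricts to a $\cZ_{H\cap U}$-measurable function on almost every coset of a subspace $U$. It pulls back under a surjective homomorphism $\pi$ to a $\cZ_{\pi^{-1}H}$-measurable function.

(e) For an invariant factor $\cY$, let $\cK_H(\cY)$ be the factor spanned by the $H$-invariant $L^\infty(\cY)$-modules of finite rank. It is invariant and increases with $\cY$. We use the Furstenberg--Zimmer dichotomy, which holds for arbitrary groups and probability algebras~\cite{EHK,Jam}: a bounded $f$ is orthogonal to $\cK_H(\cY)$ if and only if the positive definite function $h\mapsto\|\sfE(\bar f\,T^hf\,|\,\cY)\|_2^2$ has mean zero on $H$. When this function is measurable, its mean is its Loeb integral. By (a) and (c), therefore,
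\begin{equation}\label{eq:K1}
Z(\bJ,H)=\cK_H(Z(\bJ))\qquad\text{for nonempty }\bJ.
\end{equation}
We also have the familiar identity
\begin{equation}\label{eq:K2}
\cK_H(\cY)\wedge\cK_K(\cY)=\cK_{H+K}(\cY).
\end{equation}
To see the nontrivial inclusion, work in the factor on the left. A nonzero positive Hilbert--Schmidt kernel relative to $\cY$ dominates some $g\otimes\bar g$ with $g\ne0$, so it remains nonzero when averaged over $H$, and again when averaged over $K$. Apply this to $f\otimes\bar f$.

\vspace{5pt}
These facts yield the concatenation theorem of Tao and Ziegler~\cite{TZ} in the form that we need.

\begin{lem}\label{lem:concat}
$Z(\bH)\wedge Z(\bJ)\subseteq Z((H_i+J_j)_{i,j})$.
\end{lem}

\begin{proof}
Induct on the total length of the tuples. The result is clear if one is empty or both have length one. Let $\cY$ be the left side, and let $\cY_0$ be the box factor of all the sums except $H_1+J_1$. A nonzero $f\in L^\infty(\cY)$ has $\|f\|_\bH>0$. So (b) and the dichotomy give $\cY\subseteq\cK_{H_1}(Z(\bH_{\hat1})\wedge\cY)$, and this lies in $\cK_{H_1}(\cY_0)$ by induction. Likewise $\cY\subseteq\cK_{J_1}(\cY_0)$. Now apply~(\ref{eq:K2}) and~(\ref{eq:K1}).
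\end{proof}

\begin{lem}\label{lem:DC}
Suppose that Theorem~\ref{thm:D} holds whenever every $H_i$ has codimension at most $m$. Then Theorem~\ref{thm:C} holds whenever every $K+J_j$ has codimension at most $m$.
\end{lem}

\begin{proof}
Let $\bJ$ list each $J_j$ any finite number of times. By~(\ref{eq:GTZ}) and (b), the function $\sfE(f\,|\,Z(\bJ))$ is a limit of functions measurable for factors $Z(K,\dots,K)\wedge Z(\bJ)$. These factors lie in $\bigvee_j\cZ_{K+J_j}$, by Lemma~\ref{lem:concat} and the hypothesis. So $\sfE(f\,|\,Z(\bJ))$ is orthogonal to $f$, and hence is zero. The factors $Z(\bJ)$ increase to a factor containing every $\cZ_{J_j}$.
\end{proof}

It remains to prove Theorem~\ref{thm:D}. We induct first on the largest codimension $m$ of the $H_i$, over all ambient spaces at once, and then on $s$. The cases $m=0$ and $s=1$ follow from~(\ref{eq:GTZ}). By (c) we may assume that $\sum_iH_i=V$. Put $\cS:=\bigvee_i\cZ_{H_i}$. By induction, $\cS$ contains every $Z(\bH_{\hat\imath})$.

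\subsection{Reduction to a circle-valued function}

On $V\times\prod_iH_i$ write $x_\omega:=x+\omega\cdot h$. Let $\cS^{[s]}$ be the factor generated by the $\cS$-measurable functions of the separate vertices $x_\omega$. The next argument follows Furstenberg and Weiss~\cite{FW} and Host and Kra~\cite[Section 6]{HK}.

\begin{prop}\label{prop:chi}
If $Z(\bH)\not\subseteq\cS$, then there is a $\chi\in L^0(V)$, not $\cS$-measurable, such that $\sum_\omega(-1)^{|\omega|}\chi(x_\omega)$ is $\cS^{[s]}$-measurable.
\end{prop}

\begin{proof}
\emph{Step 1.}\quad By~(\ref{eq:K1}) and~(\ref{eq:K2}) we have $\cS\vee Z(\bH)\subseteq\cK_V(\cS)$. So the orthogonal complement of $L^2(\cS)$ in $L^2(\cS\vee Z(\bH))$ contains a nonzero invariant module of finite rank. Translations act ergodically, so its rank $r$ is constant. A relatively orthonormal basis, written as a column $\phi$, satisfies
\[T^h\phi=\rho_h\phi,\qquad\rho_h=\sfE(T^h\phi\cdot\phi^\ast\,|\,\cS),\]
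where $\rho$ is a $\mathrm U(r)$-valued cocycle. In particular $|\phi|$ is constant.

By (c), applied on $V\times V$, we may take $\rho_h(x)$ to be jointly measurable. For a typical $x_0$ put $u(x):=\rho_{x-x_0}(x_0)$. Then $\phi=u\,\phi(x_0)$, and $T^hu\cdot u^{-1}$ is $\cS$-measurable for almost every $h$. The set of such $h$ is a group, so it is all of $V$.

\step{2} We recall Mackey's argument. Suppose that $v$ takes values in a compact Lie group, that $\cY$ is an invariant factor, and that every $T^hv\cdot v^{-1}$ is $\cY$-measurable. Let $\nu_x$ be the conditional law of $v$ given $\cY$. Then $v(x)^{-1}\nu_x$ is invariant, and so equals a constant measure $\lambda$. It follows that $g\lambda=\nu_x$ for $\nu_x$-almost every $g$. So $\lambda$ is the Haar measure of a closed subgroup $M$, and $\nu_x$ is uniform on $v(x)M$.

Apply this to $u$, and multiply $u$ on the left by the inverse of a Borel representative of the coset $uM$. We may then assume that $u$ is independent of $\cS$ and uniformly distributed on a compact Lie group $R$. The function $\phi$ is still measurable with respect to $\cS$ and $u$. Apply the argument again to $(u(x_\omega))_\omega$ and $\cS^{[s]}$, obtaining a closed subgroup $M\le R^{\{0,1\}^s}$.

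\step{3} Suppose that each $f_\omega$ is either $\cS$-measurable or orthogonal to $\cS$, and that both kinds occur. Then both occur on some edge of the cube, say in direction $i$. For fixed $h_i$, the product of the two functions on that edge is orthogonal to $\cS\supseteq Z(\bH_{\hat\imath})$. Therefore $\int\prod_\omega f_\omega(x_\omega)=0$.

Consequently $M$ projects onto every set of $2^s-1$ coordinates. Given distinct vertices $\omega,\omega',\omega''$, it thus has elements supported on $\{\omega,\omega'\}$ and on $\{\omega,\omega''\}$ with arbitrary entries at $\omega$. Taking commutators shows that $M\supseteq[R,R]^{\{0,1\}^s}$.

An entry $\phi_1$ of $\phi$ is a nonzero function measurable for $\cS\vee Z(\bH)$, so $\|a\phi_1\|_\bH>0$ for some $a\in L^\infty(\cS)$. Since $a\phi_1\perp\cS$, the subgroup $M$ must be proper. It is therefore annihilated by a nonzero character $(\gamma_\omega)_\omega$, with $\gamma_\omega:R\to\bbT$. Choose a nonzero component $\gamma$ and let $\chi:=\gamma\circ u$. This is not $\cS$-measurable.

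The function $\prod_\omega e(\gamma_\omega(u(x_\omega)))$ is $\cS^{[s]}$-measurable. The Gowers--Cauchy--Schwarz inequality therefore gives $\|a'e(\chi)\|_\bH>0$ for some $a'\in L^\infty(\cS)$. So $e(\sum_\omega(-1)^{|\omega|}\chi(x_\omega))$ is not orthogonal to $\cS^{[s]}$. This forces the character $((-1)^{|\omega|}\gamma)_\omega$ to annihilate $M$, which is the required conclusion.
\end{proof}

\subsection{The complex of grids}

We show that no such $\chi$ exists, using the following result. For a space $N$, its nerve $N^\bullet$ has $n$th level $N^n=N^{n+1}/N$, and $L^0(N^\bullet)$ is the usual cochain complex of the group $N$.

\begin{prop}\label{prop:coh}
The inclusion $L^0(\cZ_{N^\bullet})\to L^0(N^\bullet)$ induces isomorphisms in cohomology.
\end{prop}

This is proved in Section~\ref{sec:coh}. We need it with parameters. For spaces $E$ and $U$ put
\[Q_E(U):=L^0(E\times U)/L^0(\cZ_{0\times U}).\]

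\begin{lem}\label{lem:param}
The complex $Q_E(N^\bullet)$ is acyclic.
\end{lem}

\begin{proof}
It is zero in degree $0$. Let $b$ be an internal lift of a cocycle of positive degree. By Proposition~\ref{prop:coh}, for almost every $y\in E$ there is an internal cochain $a$ such that $b_y-da$ is $\cZ_{N^n}$-measurable. Then, for every $l$, the function $e(b_y-da)$ is within $2^{-l}$ in $L^1$ of a nilsequence of some standard complexity $M_l$.

Fix $\eps>0$. Outer measure is continuous from below. So we may choose $M_1,M_2,\dots$ in turn, independently of $y$, so that for each $j$ the set of $y$ having such an $a$ with the first $j$ prescribed bounds has outer measure greater than $1-\eps$. Let $E_j$ be the internal set of $y$ for which some $a$ meets the first $j$ bounds. These sets decrease and have measure greater than $1-\eps$. By saturation there is one internal family $(a_y)$ that meets the first $j$ bounds on $E_j$, for every $j$. On $\bigcap_jE_j$ the function $b-da$ is $\cZ_{0\times N^n}$-measurable. Now patch together the solutions for a sequence $\eps\to0$.
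\end{proof}

For $\bn\in\bbZ_{\ge0}^s$, let $X_\bn$ be the space of arrays
\[\big(x+h_1^{j_1}+\dots+h_s^{j_s}\big)_{0\le j_i\le n_i},\qquad x\in V,\ h_i^j\in H_i.\]
Fixing $j_i$ gives an \textbf{$i$-slice} of the array. Alternating sums of deletions of $i$-slices define commuting differentials $\partial_1,\dots,\partial_s$ on the groups $L^0(X_\bn)$. For any multicomplex $C$ indexed in this way and any $A\subseteq\{1,\dots,s\}$, let $C_A$ be the total complex of the terms with $n_i=0$ for all $i\notin A$.

Let $H_A:=\sum_{i\in A}H_i$, and let $\cL$ be the set of these subspaces for nonempty $A$. For $K\in\cL$, a \textbf{$K$-block} $B$ is a subgrid obtained by fixing $j_i$ for each $i$ with $H_i\not\subseteq K$. The entries of an array on $B$ lie in a single coset of $K$. Let $X_B$ be the space of arrays on $B$. For $K'\supseteq K$, let $\cN(K',B)$ be the factor $\cZ_U$ of $X_B$, where $U$ consists of the arrays with entries in $K'$. We regard it as a factor of $X_\bn$.

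For an upward-closed set $\cU\subseteq\cL$, let $\cV_\cU^\bn$ be the join of the $\cN(K,B)$ over all $K\in\cU$ and all $K$-blocks $B$. By (d), the groups $L^0(\cV_\cU^\bn)$ form a subcomplex. They also have the following \textbf{substitution property}: if one $i$-slice is set equal to the translate of another by $t\in H_i$, then for almost every $t$ a $\cV_\cU$-measurable function remains $\cV_\cU$-measurable. For a block that meets all $i$-slices this is the restriction property in (d). For a block inside one slice it is translation invariance.

\begin{lem}\label{lem:indep}
Let $K$ be minimal in $\cU$, and let $\cV':=\cV^\bn_{\cU\setminus\{K\}}$. The factors $\cN(K,B)$ for the different $K$-blocks are relatively independent over $\cV'$. Conditional expectation onto $\cV'$ maps $L^2(\cN(K,B))$ into $L^2(\cW_B)$, where $\cW_B$ is the join of the $\cN(K',B)$ over $K'\in\cL$ with $K'\supsetneq K$.
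\end{lem}

\begin{proof}
We have $\cW_B\subseteq\cV'\wedge\cN(K,B)$. So it suffices to show that a function $F\in L^\infty(\cN(K,B))$ with $F\perp\cW_B$ is orthogonal to the join of all the other factors $\cN(H,B')$ that make up $\cV_\cU^\bn$.

Write $[H,B']$ for the subspace of arrays in $X_\bn$ whose entries on $B'$ lie in $H$, so that $\cN(H,B')\subseteq\cZ_{[H,B']}$. Choose indices $\mathbf j\in B$ and $\mathbf j'\in B'$. Then
\[[K,B]+[H,B']=[K',B],\qquad\text{where}\quad K':=K+H+\sum_{i:\,j_i\ne j'_i}H_i\in\cL.\]
Moreover $K'\ne K$. If $H\ne K$ this is by minimality, and if $H=K$ it is because $B'\ne B$. So $[K',B]$ has codimension less than $m$.

Restricting to the cosets of a complement of the kernel of $X_\bn\to X_B$, and using (d), we see that $F$ is orthogonal to the join of these factors $\cZ_{[K',B]}$. Lemma~\ref{lem:DC} and the inductive hypothesis on $m$ complete the proof.
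\end{proof}

\begin{lem}\label{lem:remove}
Suppose in addition that $H_i\not\subseteq K$. Then $L^0(\cV_\cU)/L^0(\cV_{\cU\setminus\{K\}})$ is acyclic for $\partial_i$.
\end{lem}

\begin{proof}
Fix all degrees except the $i$th. An array is then a list of $i$-slices, and each $K$-block lies in one slice. For $n,q\ge-1$, not both $-1$, consider arrays with slices $y_0,\dots,y_n,y'_0,\dots,y'_q$. Let $R^{n,q}$ be the group of functions measurable with respect to $\cV'$ and the factors $\cN(K,B)$ for blocks in the unprimed slices, modulo $L^0(\cV')$. Deleting unprimed or primed slices gives two differentials. The complex of interest is $R^{\bullet,-1}$, while $R^{-1,\bullet}=0$. It therefore suffices to prove that $R^{n,\bullet}$ is exact for $n\ge0$ and that $R^{\bullet,q}$ is exact for $q\ge0$, each starting in degree $-1$.

In the first case, substitute $y'_0=y_0+t$ into the cocycle equation, for a typical $t$. By the substitution property this exhibits the cocycle as a coboundary.

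In the second case, write the cocycle as $\Phi(v,\xi(y_0),\dots,\xi(y_n))$. Here $\Phi$ is Borel, $v$ is a $\cV'$-measurable real random variable, and $\xi$ is a real random variable measurable for the $K$-blocks of one slice. By Lemma~\ref{lem:indep}, the $\xi(y_j)$ are independent given $\cV'$, and the conditional law of $\xi(y_j)$ is a $\cV'$-measurable function of $y_j$ alone. Let $\zeta(y_j,\theta)$, $\theta\in(0,1)$, be its quantile function. For almost every $\theta$, the cocycle equation remains true when $\xi(y_0)$ is replaced by the $\cV'$-measurable function $\zeta(y_0,\theta)$. Make this replacement, and then substitute $y_0=y'_0+t$ for a typical $t$. Again the equation exhibits the cocycle as a coboundary.
\end{proof}

Now let $Q^\bn:=L^0(X_\bn)/L^0(\cV_\cL^\bn)$.

\begin{lem}\label{lem:acyclic}
The complex $Q_A$ is acyclic for every nonempty $A$.
\end{lem}

\begin{proof}
Remove from $\cL$, one minimal element at a time, the subspaces that do not contain $H_A$. Each of them fails to contain some $H_i$ with $i\in A$. By Lemma~\ref{lem:remove}, its removal does not change the cohomology of $Q_A$. What remains of $\cV_\cL^\bn$ is $\cN(H_A,B)$, where $B$ is the whole grid.

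Let $E$ be a complement of $H_A$ in $V$, and let $N$ be the kernel of $\prod_{i\in A}H_i\to H_A$. The resulting complex consists of the terms with $q=-1$ in
\[Q_E\Big(\Big(\prod_{i\in A}H_i^{n_i+1}\times N^{q+1}\Big)\Big/N\Big),\qquad n_i,q\ge-1,\]
where $N$ is embedded diagonally. For any spaces $U$ and $U'$, the sequence
\[0\to Q_E(U)\to Q_E(U\times U')\to Q_E(U\times U'^2)\to\cdots\]
is exact, as one sees by fixing the first $U'$-coordinate at a typical value. Since subspaces have complements, our multicomplex takes this form in the direction $q$ when all $n_i\ge0$, and in each direction $n_i$ when $q\ge0$. So $Q_A$ has the same cohomology as $Q_E(N^\bullet)$, which is acyclic by Lemma~\ref{lem:param}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:D} and~\ref{thm:C}]
Let $C$ be the multicomplex with $C^\bn=Q^{\mathbf 0}$ for $\bn\in\{0,1\}^s$, with identity maps between these terms, and with all other terms zero. The maps $\partial_1^{n_1}\cdots\partial_s^{n_s}$ define a morphism $C\to Q$. By Lemma~\ref{lem:acyclic}, $C_A\to Q_A$ is an isomorphism in cohomology for every $A$, including $A=\emptyset$.

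Filter both sides by the support of $\bn$. Induction on $|A|$ and the five lemma give the same conclusion for the parts on which the support of $\bn$ is exactly $A$. Taking $A=\{1,\dots,s\}$ and the lowest degree, we find that $\partial_1\cdots\partial_s$ is injective on $Q^{\mathbf 0}$.

Now $\cV_\cL^{\mathbf 0}=\cS$ and $\cV_\cL^{(1,\dots,1)}\supseteq\cS^{[s]}$. So the function $\chi$ of Proposition~\ref{prop:chi} cannot exist, and $Z(\bH)\subseteq\cS$. This closes the induction for Theorem~\ref{thm:D}, and Theorem~\ref{thm:C} follows by Lemma~\ref{lem:DC}.
\end{proof}

\section{Cohomology with nilsequence cochains}\label{sec:coh}

It remains to prove Proposition~\ref{prop:coh}. We shall compare both complexes with a complex of polynomials. See~\cite{May} for simplicial terminology.

\subsection{Small cocycles}

A \textbf{model} $W_\bullet$ is either the nerve of a finite group, or a simplicial nilmanifold $L_\bullet/\Gamma_\bullet$ with $L_0$ trivial that has a surjective simplicial homomorphism onto the nerve of $\bbT$. In the latter case $L_\bullet$ is a simplicial Lie group and $\Gamma_\bullet$ is a simplicial subgroup of lattices. Each $W_n$ carries its Haar measure $\sfP$. Cochains on a model are Borel functions, and identities between them hold everywhere.

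The next lemma is in the spirit of the smoothing arguments of Austin and Moore~\cite{AM} and the local corrections of Evra and Kaufman~\cite{EK}.

\begin{lem}\label{lem:small}
For $n\ge1$ and $\eta>0$ there is an $\eps>0$, independent of the model, with the following property. Any $n$-cocycle $z$ with values in $\bbZ$ or $\bbR$ and with $\sfP(z\ne0)\le\eps$ equals $db$, where $b$ takes values in the same group, $\sfP(b\ne0)\le\eta$, and $\sup|b|\le O_n(\sup|z|)$.
\end{lem}

\begin{proof}
For $w\in W_m$ and $j\le m$, let $w|_j$ be the face on the vertices $0,\dots,j$. For $\tau\in W_j$, let $\sfP_\tau$ be Haar measure on the fibre $\{w|_j=\tau\}$. The face maps satisfy
\begin{equation}\label{eq:faces}
(d_i)_\ast\sfP_\tau=\sfP_{d_i\tau}\quad(i\le j,\ j\ge1),\qquad(d_i)_\ast\sfP_\tau=\sfP_\tau\quad(i>j),
\end{equation}
because degeneracies provide sections of the corresponding maps between the kernels of the maps $w\mapsto w|_j$ on $L_\bullet$.

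\step{1} Fix $j<n$ and $\eps>0$. We construct Borel maps $\kappa_\theta:W_m\to W_{m+1}$ for $j\le m\le n$, depending on a random parameter $\theta$, such that
\begin{equation}\label{eq:cone}
d_{j+1}\kappa_\theta=\mathrm{id},\qquad d_{i+1}\kappa_\theta=\kappa_\theta d_i\quad(i>j),
\end{equation}
and such that, when $w$ has law $\sfP_\tau$, the law of $\kappa_\theta(w)$ is within $\eps$ of $\sfP_\tau$ in total variation. Thus $\kappa_\theta$ inserts a new vertex $\ast$ after the vertex $j$. For a finite group, let $\theta$ be uniform and place $\ast$ at displacement $\theta$ from the vertex $0$.

For a nilmanifold and $I\subseteq\{j+1,\dots,m\}$, let $\sigma_I$ be the face spanned by $0,\dots,j$, $\ast$ and $I$. We fill these faces in order of increasing $|I|$. When we reach $\sigma_I$, its faces that omit $\ast$ or a vertex of $I$ are known. Their union is a cone with apex $0$. Maps from such a cone into $W_\bullet$ lift to $L_\bullet$, and maps into $L_\bullet$ or $\Gamma_\bullet$ extend over the simplex, because simplicial groups are Kan complexes. So the possible fillings form one closed orbit of the rational normal subgroup $L_I$ of elements that are trivial on the known faces. Choose a filling from the invariant measure on this orbit, as a Borel function of the known faces and a seed in $[0,1]$.

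Independent uniform seeds produce exactly the law $\sfP_\tau$. Indeed, the Kan property extends any element of $L_I$ to an element of $L_{m+1}$ that is trivial on the face omitting $\ast$ and on every $\sigma_{I'}$ with $I'\not\supseteq I$. Such an element preserves $\sfP_\tau$. So under $\sfP_\tau$ the conditional law of $\sigma_I$, given the earlier faces, is $L_I$-invariant.

It remains to assign seeds consistently with~(\ref{eq:cone}). Let $t_v\in\bbT$ be the image of the edge $(0,v)$. Under $\sfP_\tau$, the $t_v$ with $v>j$ are independent and uniform. Divide $\bbT$ into many equal arcs. Let $\theta$ consist of independent uniform seeds indexed by the lists of at most $n$ arcs, and use for $\sigma_I$ the seed indexed by the arcs containing $(t_v)_{v\in I}$. With probability at least $1-\eps$ the $t_v$ lie in distinct arcs, and then the seeds used are independent.

\step{2} Put $\|z\|_j:=\sup_{\tau\in W_j}\sfP_\tau(z\ne0)$, so that $\|z\|_0=\sfP(z\ne0)$. Suppose that $1\le j<n$ and $\|z\|_{j-1}\le\eps$. We find $b$ with
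\[\|b\|_{j-1}\le\sqrt\eps,\qquad\sup|b|\le\sup|z|,\qquad\|z-db\|_j=O_n(\sqrt\eps).\]
Write $d=d'+d''$, where $d'$ collects the faces $i\le j$. Since $d''z=-d'z$, (\ref{eq:faces}) gives $\|d''z\|_j=O_n(\eps)$. With $b_\theta:=(-1)^{j+1}z\circ\kappa_\theta$, (\ref{eq:cone}) gives
\[z-d''b_\theta=(-1)^{j+1}(d''z)\circ\kappa_\theta.\]
So, for each $\tau$, at least half of all $\theta$ satisfy $\sfP_\tau(z\ne d''b_\theta)=O_n(\eps)$. A Borel set whose sections have positive measure has a Borel selector, so we may choose such a $\theta(\tau)$ in a Borel way.

Call $\tau$ bad if $\sfP_\tau(z\ne0)>\sqrt\eps$. Let $b(w):=b_{\theta(w|_j)}(w)$ if $w|_j$ is bad, and $b(w):=0$ otherwise. Then $\|z-d''b\|_j=O_n(\sqrt\eps)$. Markov's inequality gives $\|b\|_{j-1}\le\sqrt\eps$, and so $\|d'b\|_j=O_n(\sqrt\eps)$ by~(\ref{eq:faces}).

\step{3} After using Step 2 for $j=1,\dots,n-1$, we may assume that $\|z\|_{n-1}<1/(n+1)$. For any $\tau\in W_n$, (\ref{eq:faces}) then provides an $(n+1)$-simplex with last face $\tau$ such that $z$ vanishes on all its other faces. So $z(\tau)=0$.
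\end{proof}

\begin{lem}\label{lem:circle}
Let $n\ge1$. On any model:
\begin{itemize}
\item[i)] every real $n$-cocycle is a coboundary;
\item[ii)] a $\bbT$-valued $n$-cocycle that is sufficiently small in measure is the coboundary of a cochain that is small in measure, uniformly in the model.
\end{itemize}
\end{lem}

\begin{proof}
By~(\ref{eq:faces}), a bounded real cocycle $z$ is the coboundary of the function $\tau\mapsto\pm\int z\,\d\sfP_\tau$ on $W_{n-1}$, whose $L^1$ norm is at most that of $z$. For unbounded $z$, let $z'$ be a truncation at a great height. Lemma~\ref{lem:small} gives $dz'=db$, with $b$ bounded and of small support. Then $z'-b$ is a bounded cocycle and $z-z'+b$ is a cocycle of small support. Both are coboundaries, which proves (i).

For (ii), lift the cocycle to $c$ with values in $(-1/2,1/2]$. Then $dc$ is bounded, integer-valued and of small support, so it equals $db$ with $b$ of the same kind. Apply the averaging above to $c-b$.
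\end{proof}

\subsection{Free models}

An \textbf{orbit map} on $\sZ^m$ is a map $w(x)=\st(g(x){}^\ast\Gamma)\in L/\Gamma$, where $\log g$ is an internal polynomial of standard degree and $g(0)=e$. Dropping the last condition only translates the map by an element of $L$: write $g(0)$ as a finite element times an element of ${}^\ast\Gamma$, and conjugate.

Let $D$ be the group of nonstandard integers divisible by every standard positive integer. Let $\cB(D^m)$ be the group of functions $D^m\to\bbT$ that are Borel functions of an orbit map.

Fix a $\bbQ$-linear complement $\mathbb L$ of the ring $\bbQ\cdot\sZ$ in ${}^\ast\bbR$. Take a nonzero finitely generated subgroup $\Lambda<\mathbb L$ and $k\ge1$. The polynomials in $m$ variables with coefficients in $\Lambda$, zero constant term and degree at most $k$ form a graded lattice $P_{\Lambda,k}$. Let $\mathfrak f$ be the free Lie ring on its dual, modulo the terms of total degree greater than $k$. Put
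\[L:=\exp(\mathfrak f\otimes\bbR),\qquad\Gamma:=\langle\exp\mathfrak f\rangle,\qquad g(x):=\exp(\mathrm{ev}_x),\]
where $\mathrm{ev}_x:P_{\Lambda,k}\to{}^\ast\bbR$ is evaluation at $x$. The group $\Gamma$ is a lattice~\cite[Theorem 2.12]{Rag}. This defines the \textbf{free} orbit map $w_{\Lambda,k}$.

The construction is functorial for standard homomorphisms $\bbZ^m\to\bbZ^{m'}$, and it forms an inverse system as $\Lambda$ and $k$ increase. Replacing $\Lambda$ by $q^{-1}\Lambda$ for suitable $q$ moves $\Gamma$ inside any given subgroup of finite index.

\begin{lem}\label{lem:free}
\begin{itemize}
\item[i)] For standard $q\geq1$ and all sufficiently large $R\in\sZ$, the map $x\mapsto w_{\Lambda,k}(qx)$ sends Loeb measure on $[0,R)^m$ to Haar measure. Also $w_{\Lambda,k}(D^m)=L/\Gamma$.
\item[ii)] Every orbit map agrees on some $q\,\sZ^m$, with $q$ standard, with the image of a free orbit map under a homomorphism of nilmanifolds.
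\end{itemize}
\end{lem}

\begin{proof}
(i) We use the equidistribution theorem of Green and Tao~\cite[Theorem 8.6]{GT} on a cube. If equidistribution fails, then for some nontrivial horizontal character $\eta$ every coefficient of $\eta(g(qx))$ is within $O(1/R)$ of $\bbQ\cdot\sZ$. But this is a nonzero polynomial with coefficients in the countable set $\bbQ\Lambda\subset\mathbb L$. By saturation, that cannot happen for large $R$. Surjectivity on $D^m$ follows by saturation again.

(ii) Let $g'$ define an orbit map into $L'/\Gamma'$. Correcting successively along the lower central series, write $g'=\exp(A)\exp(A')$. Here $A$ and $A'$ are polynomials without constant term whose coefficients, in a rational basis, lie in $\mathbb L$ and in $\bbQ\cdot\sZ$ respectively. On some $q\,\sZ^m$ the second factor lies in ${}^\ast\Gamma'$. For large $\Lambda$ and $k$, the polynomial $A$ defines a rational Lie algebra homomorphism on $\mathfrak f\otimes\bbQ$ that sends $\mathrm{ev}_x$ to $A(x)$. Enlarging $\Lambda$ once more makes it send $\Gamma$ into $\Gamma'$.
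\end{proof}

Thus $\cB(D^m)$ is the direct limit of the groups $\Bor(L/\Gamma,\bbT)$ of Borel functions on the free nilmanifolds. It contains the group $\cP(D^m):=\bbT\oplus\bigcup P_{\Lambda,k}$ of polynomial phases.

\begin{lem}\label{lem:PB}
For the nerve of $D^r$, the inclusion $\cP(D^{r\bullet})\to\cB(D^{r\bullet})$ induces isomorphisms in cohomology.
\end{lem}

\begin{proof}
Degree $0$ is clear. Each pair $(\Lambda,k)$, applied to the nerve of $\bbZ^r$, gives a model $W_\bullet=L_\bullet/\Gamma_\bullet$. By Lemma~\ref{lem:circle}(i), the Bockstein map identifies $H^n(\Bor(W_\bullet,\bbT))$ with $H^{n+1}(\Bor(W_\bullet,\bbZ))$ for $n\ge1$. We compute the direct limit of the latter groups.

\step{1} Let $L'_n:=L_{n+1}$, with faces $d_1,\dots,d_{n+1}$. This simplicial group is contracted by the extra degeneracy $s_0$, and $d_0$ maps it onto $L_\bullet$. Put $\Delta_n:=d_0^{-1}\Gamma_n$, so that $W_n=L'_n/\Delta_n$. Consider the double complex
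\[\Bor(L'_n\times\Delta_n^q,\bbZ),\]
whose differential in $q$ is that of the right action of $\Delta_n$ on $L'_n$. For fixed $n$ it resolves $\Bor(W_n,\bbZ)$, by means of a Borel section. For fixed $q$, the contraction of $L'_\bullet$ shows that it has the same cohomology as its subcomplex $\Bor(\Delta_n^q,\bbZ)$.

By Wigner's theorem~\cite{Wig}, the Borel cohomology of a Lie group with coefficients in $\bbZ$ is the cohomology of its classifying space. The kernel of $\Delta_n\to\Gamma_n$ is contractible. So there is a natural spectral sequence
\[E_1^{n,q}=H^q(\Gamma_n,\bbZ)\ \Longrightarrow\ H^{n+q}(\Bor(W_\bullet,\bbZ)).\]

\step{2} Pass to the direct limit. A class of positive degree on $\Gamma_n$ with finite coefficients dies on a subgroup of finite index~\cite[I.2.6]{Ser}. So for $q\ge1$ the limit over lattices is a rational vector space. By Nomizu's theorem~\cite{Nom}, it is the Lie algebra cohomology $H^q(\mathfrak f\otimes\bbQ)$. This is graded, and in degrees at most $k$ it agrees with the cohomology of the free Lie algebra. Letting $k$ increase therefore kills every class with $q\ge2$.

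The row $q=0$ is constant and contributes only in degree $0$. The row $q=1$ becomes $\bigcup P_{\Lambda,k}$. Hence, for $n\ge1$, the limit of $H^{n+1}(\Bor(W_\bullet,\bbZ))$ is $H^n(\cP(D^{r\bullet}))$.

\step{3} To identify this isomorphism, regard a polynomial cocycle as a homomorphism $\eta:L_n\to\bbR$ that is integral on $\Gamma_n$. The total differential of the cochain $\lfloor\eta\circ d_0\rfloor$ on $L'_n$ has two components: $\pm\eta\circ d_0$ on $\Delta_n$, and $-d\{\eta\}$ on $W_{n+1}$. So $\eta$ corresponds, up to sign, to the Bockstein of $\eta\bmod1$. The isomorphism is thus induced by the inclusion.
\end{proof}

\subsection{Completion of the proof}

Write $N=\sZ^r/\ell\,\sZ^r$, where $r\geq1$ and $\ell$ is a diagonal matrix of infinite primes, and use the same letter for powers of $N$. Let $\bar x$ be the representative of $x$ modulo $\ell$ for which all entries of $\st(\ell^{-1}\bar x)$ lie in $[0,1)$. The following construction is taken from Manners~\cite{Man}.

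\begin{lem}\label{lem:bar}
If $w$ is an orbit map in two groups of variables, then $w(\bar x,x')$ is a Borel function of an orbit map in $(x,x')$ that is $\ell$-periodic in $x$.
\end{lem}

\begin{proof}
Let $x\in\sZ^m$, and let $w$ come from $g$. Form the nilpotent group $\bbR^m\ltimes\poly(\bbR^m,L)$, with product $(t,P)(t',P')=(t+t',P(\cdot+t')P')$ and lattice $\bbZ^m\ltimes\poly(\bbZ^m,\Gamma)$. The polynomial map
\[(x,x')\mapsto\big(\ell^{-1}x,\ a\mapsto g(x+\ell a,x')\big)\]
is $\ell$-periodic in $x$ modulo the lattice. The Borel map $(t,P)\mapsto P(-\lfloor t\rfloor)\Gamma$ is well defined on the quotient, and it sends the standard part of this point to $w(\bar x,x')$.
\end{proof}

By saturation, choose $\beta\in D$ congruent to $1$ modulo each of the primes. Then $x\mapsto\beta\bar x$ is a section of $D^r\to N$. Let $\cB(N^n)$ consist of the functions on $N^n$ that pull back into $\cB(D^{rn})$. Composing with the section shows that they are $\cZ_{N^n}$-measurable.

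\begin{proof}[Proof of Proposition~\ref{prop:coh}]
Degree $0$ is clear, so all cohomology below is in degree $n\ge1$.

\step{1} \emph{The map $\cB(N^\bullet)\to L^0(\cZ_{N^\bullet})$ is surjective in cohomology.}

By Lemma~\ref{lem:bar}, the factor $\cZ_{N^n}$ is generated by the periodic orbit maps. Let $w$ be one of these that includes the coordinate $\st(x_1/\ell_1)\in\bbT$. For each $m$, let $w_m$ be the tuple of the compositions of $w$ with all simplicial operators $N^m\to N^n$. By Lemma~\ref{lem:free}, with $R$ divisible by all the primes, the image $W_m$ of $w_m$ is a connected subnilmanifold through the identity coset, and $w_m$ sends Loeb measure to its Haar measure. Simplicial operators act by rearranging coordinates. So $W_\bullet$ is a model and $w_\bullet$ is a simplicial map.

A cocycle $c\in L^0(\cZ_{N^n})$ is therefore a limit in measure of Borel cochains $c_i$ on an increasing sequence of such models. Since $dc_i\to0$ in measure, Lemma~\ref{lem:circle}(ii) lets us assume that each $c_i$ is a cocycle everywhere. After passing to a subsequence, the same lemma gives $c_{i+1}-c_i=db_i$ with $\sum_ib_i$ convergent in measure. So $c=c_1+d\sum_ib_i$.

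\step{2} Let $I(N^\bullet)$ be the complex of internal ${}^\ast\bbT$-valued cochains. It maps onto $L^0(N^\bullet)$. By the transfer of Lemma~\ref{lem:circle}(ii) for finite groups, the kernel has no cohomology in positive degrees. \emph{So $I(N^\bullet)\to L^0(N^\bullet)$ is an isomorphism in cohomology.}

\step{3} Let $G_q$ be the group of tuples $(x_0,\dots,x_q)$ of elements of $\sZ^r$ that are congruent modulo $\ell$. It is internally isomorphic to $\sZ^{r(q+1)}$. Under this isomorphism the subgroup $G'_q$ of tuples with entries in $D^r$ becomes $D^{r(q+1)}$. The nerve in $n$ and the deletion of entries in $q$ define four double complexes:
\begin{itemize}
\item $I^{n,q}$, the internal ${}^\ast\bbT$-valued functions on $G_q^n$;
\item $\Pi^{n,q}\subset I^{n,q}$, the polynomials of standard degree;
\item $B^{n,q}:=\cB((G'_q)^n)$;
\item $M^{n,q}$, the $\bbT$-valued functions on $(G'_q)^n$ that are measurable for the $\sigma$-algebra generated by the internal sets.
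\end{itemize}
Restriction and standard part give a commutative square
\[\begin{array}{ccc}\Pi&\longrightarrow&I\\ \downarrow&&\downarrow\\ B&\longrightarrow&M.\end{array}\]
In the direction $q$, the complexes $I$, $B$ and $M$ resolve the corresponding groups of functions on $N^n$. The contraction inserts the value of a section at $x_0$ as a new first entry. For $I$ we use an internal section. For $B$ and $M$ we use $\beta\bar x_0$, which is permitted in $B$ by Lemma~\ref{lem:bar}.

\step{4} \emph{Both maps out of $\Pi$ are isomorphisms in total cohomology.}

For $\Pi\to I$, fix $q$. The polynomial cochains on $\bbZ^m$ with coefficients in any abelian group $A$ have cohomology $\operatorname{Hom}(\bigwedge^n\bbZ^m,A)$, represented by multilinear cochains. For $m=1$ this holds because differencing maps the integer-valued polynomials onto themselves with kernel $\bbZ$, and the general case follows by the K\"unneth formula. The complex of all cochains has the same cohomology, with the same representatives, and this statement transfers to internal cochains.

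For $\Pi\to B$, the image is the complex $\cP((G'_q)^n)$, whose inclusion in $B$ is an isomorphism in cohomology by Lemma~\ref{lem:PB}. The constants split off from both $\Pi$ and this image, and contribute only in total degree $0$. On polynomials without constant term, the kernel consists of those with coefficients in $\bbQ\cdot\sZ$. The substitution $x\mapsto\beta x$ annihilates this kernel. It is also homotopic to the identity in the direction $q$, through the maps
\[(x_0,\dots,x_q)\mapsto(\beta x_0,\dots,\beta x_j,x_j,\dots,x_q).\]
So this kernel is acyclic.

\step{5} By Steps 3 and 4, the groups $H^n(\cB(N^\bullet))$ and $H^n(I(N^\bullet))$ are both identified with $H^n(\Pi)$. The square shows that this identification respects their maps to $H^n(L^0(N^\bullet))$. By Step 2, the composite
\[H^n(\cB(N^\bullet))\to H^n(L^0(\cZ_{N^\bullet}))\to H^n(L^0(N^\bullet))\]
is therefore bijective. The first arrow is surjective by Step 1, so the second is bijective.
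\end{proof}

This completes the proof of Theorem~\ref{thm:C}, and so of Theorems~\ref{thm:A} and~\ref{thm:B}.

\begin{rmks}
\emph{1.}\quad Austin~\cite{AusW} asked what the shift-invariance of a canonical process implies about its law. Each coordinate of such a process is invariant under a conjugate $\alpha_j$ of the shift $\alpha$. When $G$ is nilpotent and the sequences are polynomial, Theorem~\ref{thm:B} applies: in a sated extension, the coordinate fixed by $\alpha_0$ is independent of those fixed by $\alpha_1,\dots,\alpha_k$ relative to $\bigvee_j\cZ_{\langle\alpha_0,\alpha_j\rangle}$. The process of Step 2 in the proof of Theorem~\ref{thm:A} has the further property found in Step 3 there. That property is what yields the whole groups $G(p_jp_i^{-1})$, rather than only their `leading coefficients'.

\vspace{7pt}

\emph{2.}\quad For $G=\bbZ$, the step of the relevant nilsystems is bounded in terms of the polynomials. We expect the same in Theorem~\ref{thm:A}, with a bound depending only on $G$ and $p_1,\dots,p_k$, but our proof passes to limits over the step and does not establish this.
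\end{rmks}

\begin{thebibliography}{99}\small

\bibitem{AH} J.~Andreevski and F.~Hern\'andez. On the structure of polynomial multicorrelation sequences arising from nilpotent actions. arXiv:2610.22076.

\bibitem{AusT} T.~Austin. Multiple recurrence and the structure of probability-preserving systems. Thesis, arXiv:1006.0491.

\bibitem{AusD} T.~Austin. Partial difference equations over compact Abelian groups, I: modules of solutions. arXiv:1305.7269.

\bibitem{AusP} T.~Austin. Pleasant extensions retaining algebraic structure, I and II. \emph{J. Anal. Math.} 125 and 126, 2015.

\bibitem{AusW} T.~Austin. A proof of Walsh's convergence theorem using couplings. \emph{Int. Math. Res. Not.}, 2015.

\bibitem{AM} T.~Austin and C.~C. Moore. Continuity properties of measurable group cohomology. \emph{Math. Ann.} 356, 2013.

\bibitem{Ber} V.~Bergelson. Weakly mixing PET. \emph{Ergodic Theory Dynam. Systems} 7, 1987.

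\bibitem{BL} V.~Bergelson and A.~Leibman. A nilpotent Roth theorem. \emph{Invent. Math.} 147, 2002.

\bibitem{DFKS} S.~Donoso, A.~Ferr\'e Moragues, A.~Koutsogiannis and W.~Sun. Decomposition of multicorrelation sequences and joint ergodicity. arXiv:2106.01058.

\bibitem{EHK} N.~Edeko, M.~Haase and H.~Kreidler. A decomposition theorem for unitary group representations on Kaplansky--Hilbert modules and the Furstenberg--Zimmer structure theorem. \emph{Anal. Math.} 50, 2024.

\bibitem{EK} S.~Evra and T.~Kaufman. Bounded degree cosystolic expanders of every dimension. \emph{Proc. 48th ACM STOC}, 2016.

\bibitem{FK} N.~Frantzikinakis and B.~Kuca. Joint ergodicity for commuting transformations and applications to multiple recurrence. \emph{Invent. Math.} 239, 2025.

\bibitem{FW} H.~Furstenberg and B.~Weiss. A mean ergodic theorem for $\frac1N\sum f(T^nx)g(T^{n^2}x)$. In \emph{Convergence in Ergodic Theory and Probability}, de Gruyter, 1996.

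\bibitem{GT} B.~Green and T.~Tao. The quantitative behaviour of polynomial orbits on nilmanifolds. \emph{Ann. of Math.} 175, 2012; erratum, 179, 2014.

\bibitem{GTZ} B.~Green, T.~Tao and T.~Ziegler. An inverse theorem for the Gowers $U^{s+1}[N]$-norm. \emph{Ann. of Math.} 176, 2012.

\bibitem{Hos} B.~Host. Ergodic seminorms for commuting transformations and applications. \emph{Studia Math.} 195, 2009.

\bibitem{HKpoly} B.~Host and B.~Kra. Convergence of polynomial ergodic averages. \emph{Israel J. Math.} 149, 2005.

\bibitem{HK} B.~Host and B.~Kra. Nonconventional ergodic averages and nilmanifolds. \emph{Ann. of Math.} 161, 2005.

\bibitem{Jam} A.~Jamneshan. An uncountable Furstenberg--Zimmer structure theory. \emph{Ergodic Theory Dynam. Systems} 43, 2023.

\bibitem{KKS} A.~Koutsogiannis, B.~Kuca and W.~Sun. Structure of 2-step nilpotent ergodic averages for distinct-degree polynomials. arXiv:2607.29368.

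\bibitem{Lei98} A.~Leibman. Polynomial sequences in groups. \emph{J. Algebra} 201, 1998.

\bibitem{Lei05} A.~Leibman. Convergence of multiple ergodic averages along polynomials of several variables. \emph{Israel J. Math.} 146, 2005.

\bibitem{Len} J.~Leng. Structured extensions and multi-correlation sequences. arXiv:2504.07038.

\bibitem{Man} F.~Manners. Periodic nilsequences and inverse theorems on cyclic groups. Preprint, 2014.

\bibitem{May} J.~P. May. \emph{Simplicial Objects in Algebraic Topology}. Van Nostrand, 1967.

\bibitem{Mil} L.~Mili\'cevi\'c. An inverse theorem for certain directional Gowers uniformity norms. arXiv:2103.06354.

\bibitem{Nom} K.~Nomizu. On the cohomology of compact homogeneous spaces of nilpotent Lie groups. \emph{Ann. of Math.} 59, 1954.

\bibitem{Rag} M.~S. Raghunathan. \emph{Discrete Subgroups of Lie Groups}. Springer, 1972.

\bibitem{Ser} J.-P. Serre. \emph{Galois Cohomology}. Springer, 1997.

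\bibitem{Tao} T.~Tao. \emph{Higher Order Fourier Analysis}. Amer. Math. Soc., 2012.

\bibitem{TZ} T.~Tao and T.~Ziegler. Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors. \emph{Discrete Anal.} 2016:13.

\bibitem{Wal} M.~N. Walsh. Norm convergence of nilpotent ergodic averages. \emph{Ann. of Math.} 175, 2012.

\bibitem{Wig} D.~Wigner. Algebraic cohomology of topological groups. \emph{Trans. Amer. Math. Soc.} 178, 1973.

\bibitem{Zie} T.~Ziegler. Universal characteristic factors and Furstenberg averages. \emph{J. Amer. Math. Soc.} 20, 2007.

\end{thebibliography}

\end{document}
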